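\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\UGB}{\textsc{Unrelated Graph Balancing}}
\newcommand{\LP}{\mathbf{LP}}
\newcommand{\LPF}{\mathbf{LP}_{\mathcal F}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\last}{\mathrm{end}}
\newcommand{\Case}[1]{\par\smallskip\noindent\textbf{Case #1:}}

\title{Breaking the Factor 2 for Unrelated Graph Balancing\\ without Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\UGB{} is makespan minimization on unrelated machines when every job can run on at most two machines, with arbitrary processing times on the two. The configuration LP has integrality gap $2$ already in this case. It has remained open whether the $2$-approximation of Lenstra, Shmoys, and Tardos (1990) can be improved by a constant. Better ratios are known when a trusted oracle names the machines that process long jobs in an optimal schedule.

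We show that the factor $2$ can be broken with no oracle. There is an absolute constant $\eps_0>0$ such that \UGB{} has a deterministic polynomial-time $(2-\eps_0)$-approximation. The algorithm computes its own set of machines that may receive a long job. It does so with a linear program over the chains of reassignments that a long job forces, and with a selection procedure that finds compatible trees of such reassignments for all the relevant long jobs at once. The constant $\eps_0$ is very small.
\end{abstract}

\section{Introduction}

In the problem $R||C_{\max}$, $n$ jobs are to be assigned to $m$ unrelated machines so that the largest load is as small as possible. Lenstra, Shmoys, and Tardos~\cite{LST90} gave a $2$-approximation. Ebenlendr, Kr\v{c}\'al, and Sgall~\cite{EKS14} obtained the ratio $1.75$ when each job can run on at most two machines and takes the same time on both. If the two times may differ, even the configuration LP has integrality gap $2$~\cite{EKS14,VW14}. Verschae and Wiese~\cite{VW14} identified this case as the core difficulty for LP-based approaches to $R||C_{\max}$. To our knowledge, no ratio bounded away from $2$ was known for it; see also~\cite{SY19,BR23}.

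Schieber, Shachnai, and Tamir~\cite{SST26} recently showed that a weak form of advice gives the ratio $\sqrt3$ for $R||C_{\max}$. Their oracle names only the machines that process a long job in an optimal schedule. Their LP forbids long jobs elsewhere and charges a long job only up to the threshold that defines it. We keep both of these features and remove the oracle. The observation behind our algorithm is that the advice need not come from an optimal schedule. Any set of machines will do, provided that some fractional assignment puts long jobs only on these machines and leaves a small constant margin on each of them.

\paragraph{Problem Studied.}
An instance of \UGB{} has processing times $p_{ij}\in\mathbb Z^+\cup\{\infty\}$, and for each job $j$ one or two of the values $p_{ij}$ are finite. A schedule assigns every job to a machine. The load of a machine is the total processing time of its jobs, and the makespan is the largest load. Equivalently, one orients a multigraph in which each edge has a separate weight for each endpoint, so as to minimize the largest incoming weight.

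\subsection{Our Contributions}

Our main result (Theorem~\ref{thm:main}) is a deterministic polynomial-time $(2-\eps_0)$-approximation for \UGB, where $\eps_0>0$ is an absolute constant. It assumes nothing about the graph or the processing times. Table~\ref{tab:results} compares it with earlier bounds.

\begin{table}[htb]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|c|c|}
\hline
The two processing times of a job & Advice & Ratio\\ \hline
Equal & none & $1.75$~\cite{EKS14}\\ \hline
Within a factor $c$ & none & $2-\Omega(1/c)$~\cite{SY19}\\ \hline
Arbitrary & machines with long jobs & $\sqrt3$~\cite{SST26}\\ \hline
Arbitrary & none & $2-1/m$~\cite{SV05}\\ \hline
Arbitrary & none & $\boldsymbol{2-\eps_0}$\\ \hline
\end{tabular}
\caption{\small Polynomial-time guarantees with at most two machines per job. The new bound is in bold.}
\label{tab:results}
\end{table}

The result is qualitative. Our constants give $\eps_0<2^{-20000}$, and the running time is a polynomial of very large degree.

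\paragraph{Organization.}
Section~\ref{sec:warmup} gives the rounding step, and Section~\ref{sec:lp} strengthens the linear program. Section~\ref{sec:main} proves the main theorem from a lemma that supplies the substitute for the advice. Section~\ref{sec:plan} derives that lemma from a selection theorem, which is proved in Section~\ref{sec:select}. Section~\ref{sec:discussion} lists open questions.

\subsection{Techniques}

\paragraph{Capping long jobs.}
Suppose that an LP solution puts a total fraction $h$ of long jobs on a machine. Capping their processing times frees $\Omega(h)$ of its capacity, and the rounding preserves this gain. The difficulty lies with machines on which $h$ is positive but tiny. Forbidding long jobs on them returns work to their neighbors, and this can use up the margin of those neighbors. So some of these machines must accept long jobs, and they must in turn pass work to others.

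\paragraph{The forest of consequences.}
A job whose length is almost the makespan forces nearly all other work off its machine. Each displaced job has only one other place to go. We can therefore write down the likely consequences of a long job as a tree without knowing the optimal schedule. A part of this tree of polynomial size suffices. An LP with a variable for each tree vertex guarantees that nearby vertices do not compete for a machine, and that competition grows only slowly with distance.

\paragraph{Serving all roots at once.}
Because of the cap, a machine passes on a smaller fraction of its work than the fraction of a long job that it receives. After a constant number of levels, a small share of the branches is therefore enough. We use this freedom twice. First we thin a single tree until it has no internal conflicts. Then we let the trees compete for machines, each using only a small part of its branches and keeping the rest as replacements. A root that fails tries again with twice the priority. An amortized argument bounds the number of attempts by three times the number of roots.

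\subsection{Prior Work}

\paragraph{Graph balancing.}
No ratio below $3/2$ is possible unless $\mathrm P=\mathrm{NP}$, even with equal processing times~\cite{EKS14}. For equal times, Jansen and Rohwedder~\cite{JR19} proved that the configuration LP has gap below $1.75$. Huang and Ott~\cite{HO16} and Schwartz and Yeheskel~\cite{SY19} obtained ratios below $2$ for several extensions that restrict the weights. For $R||C_{\max}$ with only two distinct processing times, Bamas et al.~\cite{BLMRS24} gave the ratio $2-n^{-c}$ for every fixed $c>0$.

\paragraph{Advice on long jobs.}
The starting point of this paper is~\cite{SST26}. Earlier, Verschae and Wiese~\cite{VW14} obtained the ratio $5/3$ when one knows which machines process a job of length at least two thirds of the optimal makespan. Our rounding is the slot construction of Shmoys and Tardos~\cite{ST93}, combined with the constraint on large jobs from~\cite{EKS14}.

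\paragraph{Trees in max-min allocation.}
Linear programs indexed by paths were used for max-min allocation by Bateni, Charikar, and Guruswami~\cite{BCG09} and by Chakrabarty, Chuzhoy, and Khanna~\cite{CCK09}. Bamas and Rohwedder~\cite{BR23} distinguished local from global congestion, and combined random thinning with pruning. They obtained a $\mathrm{poly}(\log\log n)$-approximation for max-min degree arborescence in quasi-polynomial time. Lemma~\ref{lem:onetree} builds on these ideas. We use the ellipsoid method in the round-or-cut manner of Carr et al.~\cite{CFLP00}.

\section{Warmup: Rounding with Capped Processing Times}
\label{sec:warmup}

Fix a target makespan $T$, and scale the processing times so that $T=1$. A \emph{pair} is $t=(i,j)$ with $p_t:=p_{ij}\le1$. We say that $t$ lies \emph{on} machine $i$, and we write $P_i$ for the set of pairs on $i$. There are at most $2n$ pairs. If the job of $t$ has a second pair, that pair is the \emph{opposite} of $t$, denoted $\bar t$. A schedule \emph{uses} $(i,j)$ if it assigns $j$ to $i$.

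\begin{figure}[htb]
\centering
\fbox{\begin{minipage}{0.8\linewidth}\small
\begin{align}
\LP\qquad &\sum_{i:\,p_{ij}\le 1}x_{(i,j)}=1 &&\text{for every job }j \label{lp:job}\\
&\sum_{t\in P_i}p_tx_t\le1 &&\text{for every machine }i \label{lp:load}\\
&\sum_{t\in P_i:\,p_t>1/2}x_t\le1 &&\text{for every machine }i \label{lp:big}\\
&x\ge0\nonumber
\end{align}
\end{minipage}}
\caption{The basic relaxation $\LP$}
\label{fig:lp}
\end{figure}

Every schedule of makespan at most $1$ satisfies the program in Figure~\ref{fig:lp}. A \emph{fractional assignment} is a nonnegative vector that satisfies~\eqref{lp:job}. The \emph{mass} of a set of pairs is the sum of their entries.

\begin{lemma}\label{lem:round}
Let $x$ be a fractional assignment. Suppose that each machine $i$ has a cap $\tau_i$ such that the pairs on $i$ with $p_t>\tau_i$ have mass at most $1$. Then one can find in polynomial time a schedule in which the load of each machine $i$ is at most
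\[
\max\{p_t: t\in P_i,\ x_t>0\}+\sum_{t\in P_i}\min\{p_t,\tau_i\}\,x_t .
\]
\end{lemma}
\begin{proof}
As in~\cite{ST93}, pour the mass on each machine into consecutive slots of capacity $1$, in non-increasing order of $p_t$. This gives a fractional matching of all jobs into slots. Take an integral matching of all jobs in its support. The first slot contributes at most the first term. A job in slot $k+1$, for $k\ge1$, has length at most $\tau_i$ and is no longer than any job in slot $k$. Slot $k$ is full, so this length is at most the contribution of slot $k$ to the sum.
\end{proof}

We call the sum in Lemma~\ref{lem:round} the \emph{capped load} of $i$. The lemma shows why advice helps. Suppose that we know which machines process a job longer than $3/4$ in some schedule of makespan at most $1$, and set all caps to $1/2$. We may require capped load at most $3/4$ on these machines, and forbid such jobs on all others. Rounding then gives makespan at most $7/4$. The rest of the paper builds a fractional assignment of this kind, with a much smaller margin, without advice.

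\section{A Stronger Linear Program}
\label{sec:lp}

We first fix the constants. Let $\theta=2^{-35}$ and $Z=40800/\theta$. Let $L$ be the least integer with $\frac1{264}\left(\frac{265}{264}\right)^{L-1}\ge16Z$, and put
\[
\Gamma=4^LZ,\qquad \beta=\frac{1}{4^{L+1}(\Gamma+32)} .
\]
Let $\eps>0$ be a constant that is sufficiently small in terms of these, with $\sqrt\eps$ rational. Put
\[
\eta=\eps/10,\qquad \delta=\eta/32,\qquad \eps_0=\delta/16 .
\]

Throughout this section, $x$ is a fixed solution of $\LP$. Machine $i$ is \emph{loose} if $\sum_{t\in P_i}\min\{p_t,\frac12\}x_t\le1-\eps$, and \emph{tight} otherwise. Loose machines have cap $\frac12$, and tight machines have cap $\frac23$. We write $\hat p_t$ for the capped processing time of $t$. By~\eqref{lp:load}, every tight machine $i$ satisfies
\begin{equation}\label{eq:tight}
\sum_{t\in P_i:\,p_t>2/3}x_t\le6\eps .
\end{equation}
Two kinds of pairs need special care.
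\begin{itemize}
\item A \emph{gate} is a pair $t$ on a tight machine with $p_t>1-\eps$. It is \emph{common} if $x_t\ge\eta$, and \emph{rare} otherwise.
\item A \emph{relay} is a pair $t$ on a loose machine with $p_t>\frac12$.
\end{itemize}

\subsection{Removing the Rare Gates and Moving Mass}

Let $D$ be the smallest set of pairs that contains all rare gates and has the following property: if $s\in D$ and $\bar s$ is a relay, then all other relays on the machine of $\bar s$ belong to $D$. By~\eqref{lp:big}, these other relays have mass at most $1-x_{\bar s}=x_s$. By induction, every $s\in D$ has $x_s<\eta$, and in particular $\bar s$ exists.

Define a fractional assignment $z$ by setting $z_s=0$ and $z_{\bar s}=1$ for $s\in D$, and $z_t=x_t$ for all other pairs. Then $z\le(1+2\eta)x$. The relays on a machine still have mass at most $1$, because if one of them was raised then all the others were set to zero.

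For a relay $s\in D$, exactly one $s'\in D$ has as its opposite a relay on the machine of $s$; two such pairs would violate~\eqref{lp:big}. Call $s'$ the \emph{next} pair after $s$. By induction on the construction of $D$, following next pairs from any $s\in D$ leads to a rare gate $\last(s)$. Thus $D$ is a union of trees directed towards the rare gates, and the immediate predecessors of any $s'$ have $x$-mass at most $x_{s'}$. For a tight machine $i$, let $D_i=\{s\in D:\bar s\in P_i\}$, and let $D^*=\bigcup_iD_i$. The pairs of $D^*$ have no predecessors. Hence every rare gate $t$ satisfies
\begin{equation}\label{eq:intree}
\sum_{s\in D^*:\ \last(s)=t}x_s\le x_t .
\end{equation}

Adding mass to a relay may displace the other relays on its machine. To record this, define a directed graph on the pairs. It has an arc from $t$ to $\bar e$ whenever $t$ and $e$ are distinct relays on one machine, $z_e>0$, and $\bar e$ exists. Let $R(s)$ be the set of pairs reachable from $s$, including $s$. Call $s$ \emph{consistent} if
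\begin{itemize}
\item $R(s)$ induces a tree directed away from $s$, and
\item for each relay $t\in R(s)$, every other relay $e$ on its machine with $z_e>0$ has an opposite.
\end{itemize}
The \emph{room} $g_t$ of a pair $t$ is $1-z_t$ if $t$ is not a relay. For a relay, $g_t$ is $1$ minus the $z$-mass of all relays on its machine. If $s$ is consistent, then so is every pair in $R(s)$, and induction on the tree gives
\begin{equation}\label{eq:room}
\sum_{t\in R(s)}g_t=1-z_s .
\end{equation}
Every $s\in D$ is consistent. Here $R(s)$ is the path of next pairs, $\last(s)$ has room $1$, and the other pairs on the path have room $0$.

Let $s$ be a consistent pair that has an opposite, and let $t\in R(s)$. To \emph{send} mass $a$ from $s$ to $t$ means to move mass $a$ from $\bar s'$ to $s'$ for every pair $s'$ on the path from $s$ to $t$. This lowers $\bar s$ and raises $t$. Everywhere else it exchanges mass between two relays on one machine, which changes neither the relay mass nor the capped load of that machine.

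\begin{claim}\label{cl:send}
Starting from $z$, perform any collection of such operations in which each pair $t$ is the destination of total mass at most $g_t$. The result is a fractional assignment.
\end{claim}
\begin{proof}
All mass moved from $\bar s'$ to $s'$ has its destination in $R(s')$. By~\eqref{eq:room}, it amounts to at most $1-z_{s'}=z_{\bar s'}$.
\end{proof}

\subsection{The Forest of Consequences}

We build a rooted forest $\mathcal F$ that depends on $x$. Each vertex $b$ \emph{carries} a pair $t(b)$ and lies on the machine of that pair. Many vertices may carry the same pair. There is one root for each common gate. A \emph{gate vertex} is a root or a vertex that carries a rare gate. All other vertices are \emph{sinks}, and they have no children. We write $b\preceq a$ if $b$ is in the subtree of $a$, including $b=a$.

For a gate vertex $b$ on machine $i$, let $E(b)=\{e\in P_i: e\ne t(b),\ z_e>0\}$. To \emph{expand} $b$, take each $e\in E(b)$ whose opposite exists and is consistent, and each $t\in R(\bar e)$ with $g_t>0$. Create a child $c$ \emph{through} $e$, with
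\[
t(c)=t,\qquad s(c)=\bar e,\qquad v_c=\hat p_e\,g_t .
\]
We call $v_c\le\frac23$ the \emph{volume} of $c$. By~\eqref{eq:room}, if there are children through $e$, their total volume is $\hat p_ez_e$. Machine $i$ is tight, and $z\ge x$ on its pairs other than gates. So~\eqref{eq:tight} gives
\begin{equation}\label{eq:volume}
1-4\eps\ \le\sum_{e\in E(b)}\hat p_ez_e\ \le\ 1+2\eta .
\end{equation}

Let $\pi(b)$ be the product of the volumes on the path from the root to $b$, with $\pi=1$ at a root. A vertex is \emph{major} if $\pi(b)\ge(3n)^{-L}$. We expand exactly those gate vertices that are major or lie at distance less than $2L$ below a major vertex.

The forest has size $n^{O(L)}$. Indeed, major vertices have depth $O(L\log n)$. By~\eqref{eq:volume} there are at most $2^d(3n)^L$ of them at depth $d$ of a tree. Finally, every vertex has at most $2n^2$ children.

The \emph{resources} are the pairs and the machines. A non-root vertex $b$ has size $1$ on the resource $t(b)$, size $p_{t(b)}$ on its machine, and size $0$ on all other resources. Roots have size $0$ everywhere. Figure~\ref{fig:lpf} gives a linear system in variables $y$, whose right-hand side depends on a vector $u$ indexed by the pairs.

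\begin{figure}[htb]
\centering
\fbox{\begin{minipage}{0.95\linewidth}\small
\begin{align}
\LPF(u)\quad & y_b=u_{t(b)} &&\text{for every root }b \label{f:root}\\
& 0\le y_{b,e}\le y_b &&\text{for }b\text{ expanded},\ e\in E(b) \label{f:range}\\
& y_c=y_{b,e} &&\text{for every child $c$ of $b$ through }e \label{f:child}\\
& y_{b,e}=0 &&\text{if $b$ has no child through }e \label{f:stuck}\\
& \sum_{e\in E(b)}p_e(y_b-y_{b,e})\le\eps\,y_b &&\text{for $b$ expanded} \label{f:leave}\\
& \sum_b\size(b,t)\,y_b\le u_t &&\text{for every pair }t \label{f:global}\\
& \sum_{b\preceq a}\size(b,r)\,y_b\le y_a &&\text{for every vertex $a$ and resource }r \label{f:local}
\end{align}
\end{minipage}}
\caption{The linear system $\LPF(u)$}
\label{fig:lpf}
\end{figure}

The variable $y_b$ indicates that all assignments on the path to $b$ take place, and $y_{b,e}$ indicates that, in addition, $e$ is not used. Constraint~\eqref{f:leave} says that little work stays next to a gate. Constraint~\eqref{f:global} limits the use of a pair by the whole forest. Constraint~\eqref{f:local} limits the use of a resource inside each subtree.

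\begin{lemma}\label{lem:valid}
If $u$ is the indicator vector of a schedule of makespan at most $1$, then $\LPF(u)$ is feasible. This holds whichever solution $x$ of $\LP$ was used to build $\mathcal F$.
\end{lemma}
\begin{proof}
If the schedule uses a relay, it uses no other relay on the same machine. Those relays therefore have opposites, which are used. Also, every pair has at most one used in-neighbor in the directed graph, because its in-neighbors are relays on a single machine. A pair whose opposite lies on a tight machine has no in-neighbors at all. Hence, if such a pair $s$ is used, then $s$ is consistent and all of $R(s)$ is used.

Call a root \emph{true} if its pair is used. Call a non-root vertex $c$ true if its parent is true and $s(c)$ is used. A true vertex carries a used pair. Let $y_b$ be the indicator that $b$ is true, and let $y_{b,e}=y_b(1-u_e)$. Then \eqref{f:root}--\eqref{f:leave} hold.

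For~\eqref{f:global} and~\eqref{f:local}, it suffices to show that two true non-root vertices $c,c'$ with $t(c)=t(c')$ are equal. We use induction on the depth of $c$. There is only one way to go back from $t(c)$ through used in-neighbors, so $s(c)=s(c')$. The two parents therefore lie on one machine. They carry used gates, and hence the same gate. If this gate is common, both parents are its root. If it is rare, they are equal by induction. A child is determined by its parent and the pairs $s(c)$ and $t(c)$, so $c=c'$.
\end{proof}

\section{Unrelated Graph Balancing}
\label{sec:main}

Suppose that $\mathcal F$ was built from $x$ and that $y$ solves $\LPF(x)$. We now define the object that takes the place of the advice.

For a non-root vertex $c$ with $s(c)\in D$, let $\kappa_c=x_{s(c)}/\delta$. For every other vertex, let $\kappa_c=0$. Thus $0\le\kappa_c\le32$, and $\kappa_c=0$ for all sinks.

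A \emph{plan} has two parts. The first is a set of expanded gate vertices, called \emph{open}, that contains all roots and is closed under taking parents. The second is a number $\alpha_c$ for each open vertex and for each child of an open vertex. We require the following.
\begin{enumerate}
\item[(P1)] Roots have $\alpha_c=0$. Open vertices have $-\kappa_c\le\alpha_c\le\Gamma$. Gate vertices that are not open have $\alpha_c=-\kappa_c$. Sinks have $\alpha_c\in\{0,1\}$, and a sink with $\alpha_c=1$ is called \emph{loaded}.
\item[(P2)] Every open vertex $b$ satisfies $\sum_{c\text{ child of }b}v_c\alpha_c\ \ge\ \frac23\alpha_b+\frac18$.
\item[(P3)] The open vertices and the loaded sinks are divided into \emph{shallow} and \emph{deep} ones. Roots are shallow, and a loaded sink has the type of its parent. Every shallow open vertex $b$ has $y_b\ge0.9\eta$. The deep vertices have total size at most $1.06$ on each resource.
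\end{enumerate}
The number $\alpha_c$ measures, in units of $\delta$, how much more than in $x$ is sent to $c$. Long jobs will be allowed only on loose machines and on machines with an open vertex. The next lemma is proved in Section~\ref{sec:plan}.

\begin{lemma}\label{lem:plan}
Given $x$ and a solution $y$ of $\LPF(x)$, a plan can be computed in polynomial time.
\end{lemma}

\begin{theorem}\label{thm:main}
\UGB{} has a deterministic polynomial-time $(2-\eps_0)$-approximation algorithm.
\end{theorem}
\begin{proof}
By binary search over the integer $T$, it suffices either to find a schedule of makespan at most $2-\eps_0$ in the scaled instance, or to certify that no schedule has makespan at most $1$.

Given a point $x$, we first test the constraints of $\LP$. If they hold, we build $\mathcal F$ from $x$ and test whether $\LPF(x)$ is feasible. If it is not, Farkas' lemma gives a linear inequality that $x$ violates and that holds for every $u$ with $\LPF(u)$ feasible. By Lemma~\ref{lem:valid}, this inequality holds for all schedules of makespan at most $1$. The coefficients in Figure~\ref{fig:lpf} involve only $\eps$ and the processing times. A basic Farkas certificate therefore has encoding length polynomial in the instance, independently of $x$.

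We run the ellipsoid method~\cite{GLS88} with this separation routine, on the polytope defined by $\LP$ and all inequalities that the routine can return. In polynomial time it either shows that this polytope is empty, or reaches a solution $x$ of $\LP$ with $\LPF(x)$ feasible. In the first case no schedule has makespan at most $1$. In the second case we compute a plan by Lemma~\ref{lem:plan}, and turn it into a fractional assignment as follows.

Write $\alpha^+=\max\{\alpha,0\}$ and $\alpha^-=\max\{-\alpha,0\}$. Let $O_i$ be the set of open vertices on machine $i$. Consider $s\in D_i$. By~\eqref{eq:tight}, $\bar s$ is not a gate. So each $b\in O_i$ has exactly one child $c$ with $s(c)=s$. This child carries $\last(s)$ and has volume $\hat p_{\bar s}$. Let $\zeta_s$ be the least value of $\alpha_c^-$ over these children, and let $\zeta_s=x_s/\delta$ if $O_i$ is empty. By (P1), $0\le\delta\zeta_s\le x_s$. We obtain $x'$ from $z$ in two steps.
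\begin{enumerate}
\item[(i)] For each $s\in D^*$, send mass $x_s-\delta\zeta_s$ from $s$ to $\last(s)$.
\item[(ii)] For each $c$ that is a non-root open vertex or a deep loaded sink, send mass $\delta\alpha_c^+g_{t(c)}$ from $s(c)$ to $t(c)$.
\end{enumerate}
Nothing is sent for shallow sinks.

By (P3), a pair is carried by at most one deep vertex. By (P3) and~\eqref{f:global}, a rare gate is carried by at most one shallow open vertex. Together with~\eqref{eq:intree}, this shows that a rare gate receives at most $\eta+2\Gamma\delta\le1$, which is its room. Any other pair $t$ receives at most $\delta g_t$. So $x'$ is a fractional assignment by Claim~\ref{cl:send}. We apply Lemma~\ref{lem:round} to $x'$, and check its hypothesis and its bound on each machine $i$.

\Case{1} Machine $i$ is loose. At most two deep sinks carry relays on $i$. Each adds a $\delta$ fraction of the unused relay mass, so the relay mass stays at most $1$. The capped load is at most $(1-\eps)(1+2\eta)+2\delta\le1-\eps/2$. The final load is at most $2-\eps/2$.

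\Case{2} Machine $i$ is tight. Let $h_i\le6\eps$ be the $x$-mass of its gates, and let $n_i$ be the number of shallow vertices in $O_i$. By (P3), \eqref{f:root} and~\eqref{f:global}, these vertices carry distinct gates, each of $x$-mass at least $0.9\eta$. Hence $0.9\eta\,n_i\le h_i$, and $n_i\le67$. The pairs on $i$ with $p_t>\frac23$ have mass at most $6\eps$ after step (i). Step (ii) adds at most $(n_i+1)\Gamma\delta$. The total is below $1$, as Lemma~\ref{lem:round} requires.

\Case{2.1} The set $O_i$ is empty. Then $i$ has no common gate. By (P1), every $s\in D^*$ with $\last(s)\in P_i$ has $\delta\zeta_s=x_s$. So $x'$ is zero on all gates of $i$. The capped load is at most $1+2\eta+2\delta$, and the final load is at most $(1-\eps)+1+2\eta+2\delta\le2-\eps/2$.

\Case{2.2} The set $O_i$ is not empty. The capped load of $i$ under $x$ is at most $1-h_i/4\le1-7\delta n_i$. After step (i), the pair $\bar s$ has mass $x_{\bar s}+\delta\zeta_s$ for each $s\in D_i$. By~\eqref{eq:intree}, a rare gate $t$ then has mass at most $x_t-\delta\sum_{s\in D^*:\,\last(s)=t}\zeta_s$.

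In step (ii), each $b\in O_i$ adds $\frac23\delta\alpha_b^+$ to the capped load. Each child $c$ of $b$ removes $\delta v_c\alpha_c^+$, unless $c$ is a shallow sink. By~\eqref{eq:volume}, these exceptions account for at most $2\delta n_i$. The deep sinks on $i$ add at most $\delta\omega_i$, where $\omega_i\le1.06$ is their total size on $i$. So the capped load under $x'$ is at most $1+\delta(\Delta_i+\omega_i-5n_i)$, where
\[
\Delta_i=\sum_{s\in D_i}\hat p_{\bar s}\,\zeta_s\ -\ \frac23\sum_{s\in D^*:\,\last(s)\in P_i}\zeta_s\ +\ \sum_{b\in O_i}\Big[\tfrac23\alpha_b^+-\sum_{c\text{ child of }b}v_c\alpha_c^+\Big].
\]

We show that $\Delta_i\le-\frac18$. Every bracket is non-positive: this is clear if $\alpha_b\le0$, and follows from (P2) otherwise. Choose $b\in O_i$ with the least $\alpha_b^-$. By (P2), its bracket is at most
\[
-\tfrac18+\tfrac23\alpha_b^--\sum_{c\text{ child of }b}v_c\alpha_c^- .
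\]
By the definition of $\zeta_s$, the sum here is at least the first sum in $\Delta_i$. It remains to cancel $\frac23\alpha_b^-$ when it is positive. In that case $s(b)\in D^*$ and $\last(s(b))=t(b)\in P_i$. Every child $c$ in the definition of $\zeta_{s(b)}$ either belongs to $O_i$ or has $\alpha_c^-=\kappa_c=\kappa_b$. Both alternatives give $\alpha_c^-\ge\alpha_b^-$. So $\zeta_{s(b)}\ge\alpha_b^-$, and the second sum in $\Delta_i$ cancels the term.

If $n_i\ge1$, then $\omega_i-5n_i<0$. If $n_i=0$, then a deep open vertex has size more than $1-\eps$ on $i$, so $\omega_i\le0.06+\eps\le\frac1{16}$. In both cases the capped load is at most $1-\delta/16$, and the final load is at most $2-\delta/16=2-\eps_0$.
\end{proof}

\section{Computing a Plan}
\label{sec:plan}

We group the vertices of $\mathcal F$ into blocks of constant depth, such that each block needs only a small share of the blocks below it. The choice among these blocks is made by a theorem that does not refer to scheduling.

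\subsection{The Selection Theorem}

A \emph{claim forest} is a finite rooted forest with the following data. We call its elements \emph{nodes}, to distinguish them from the vertices of $\mathcal F$. Every non-root node $c$ has a \emph{share} $q_c\in(0,\theta]$, and the shares of the children of a non-leaf node sum to $1$. Every node has a list of \emph{claims}. A claim $k$ names a resource and has a \emph{size} $\sigma_k>0$ and an \emph{importance} $\mu_k>0$. The importances at each node sum to at most $1$. The forest is \emph{$d_0$-sparse} if the following hold.
\begin{enumerate}
\item[(S1)] Nodes of depth less than $d_0$ have no claims.
\item[(S2)] For every $d\ge d_0$, the nodes of depth $d$ claim total size at most $4^d$ on each resource. The same holds for the nodes at distance $d$ below any one node.
\item[(S3)] Any node and its descendants within distance $2d_0$ together claim total size at most $1.01$ on each resource.
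\end{enumerate}

\begin{theorem}\label{thm:select}
For every $\beta\in(0,1)$ there is a number $d(\beta)$ with the following property. Given a $d_0$-sparse claim forest with $d_0\ge d(\beta)$, one can in polynomial time select a set of nodes, and grant some of their claims, so that:
\begin{enumerate}
\item[(a)] all roots are selected, and so is the parent of each selected node;
\item[(b)] the selected children of each selected non-leaf node have total share at least $\theta$;
\item[(c)] at each selected node, the claims that are not granted have total importance at most $\beta$;
\item[(d)] the granted claims have total size at most $1.06$ on each resource.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:select}.

\subsection{Proof of Lemma~\ref{lem:plan}}

Call a vertex of $\mathcal F$ \emph{regular} if it is a root, or if it is a child $c$ of a regular vertex $b$ with $y_c\ge(1-\sqrt\eps)y_b$. Let $b$ be regular and expanded. Then $y_b>0$, and by~\eqref{f:leave} the pairs $e\in E(b)$ with $y_{b,e}<(1-\sqrt\eps)y_b$ have total processing time at most $\sqrt\eps$. So the irregular children of $b$ have total volume at most $\sqrt\eps$. By~\eqref{eq:volume} and~\eqref{f:stuck}, its regular children have total volume at least $0.99$.

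For $b\preceq a$, the \emph{influence} $I(a,b)\le1$ is the product of $\frac32v_c$ over the vertices $c\ne a$ on the path from $a$ to $b$. The children of a vertex have total influence at most $2$ on it. Let $I_j(a)$ be the sum of $I(a,b)$ over the regular gate vertices $b$ at distance $j$ below $a$. A regular gate vertex $a$ is \emph{weak} if
\begin{equation}\label{eq:weak}
33\,I_j(a)\le\frac18\sum_{l<j}I_l(a)\qquad\text{for some }1\le j\le L,
\end{equation}
and \emph{strong} otherwise. We use these terms only for vertices within distance $L$ below a major vertex, so the levels in question are fully present in $\mathcal F$. For a strong vertex, the partial sums $\sum_{l\le j}I_l(a)$ grow by a factor of at least $\frac{265}{264}$ at each step. The choice of $L$ then gives $I_L(a)\ge16Z$.

\paragraph{Blocks.}
For a weak vertex $a$, fix $j$ as in~\eqref{eq:weak}. Its \emph{block} $B(a)$ consists of the regular gate vertices at distances $0,\dots,j-1$ below $a$.

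Now let $a$ be strong and major. Let $S(a)$ be the part of $I_L(a)$ contributed by strong vertices. The block $B(a)$ contains the regular gate vertices at distances $0,\dots,L-1$ below $a$, and is completed as follows.
\begin{itemize}
\item If $S(a)<I_L(a)/600$, it also contains $B(c)$ for every weak vertex $c$ at distance $L$.
\item Otherwise it contains nothing else, and we call $a$ \emph{branching}. The strong vertices $c$ at distance $L$ are the \emph{successors} of $a$. They have \emph{raw shares} $I(a,c)/S(a)$, each at most $1/S(a)\le\theta/2$.
\end{itemize}
Weak vertices, and strong major vertices that are not branching, are \emph{terminal}.

Starting from the roots and repeatedly taking successors, we obtain a forest of nodes. Its leaves are terminal or not major. Call a node \emph{viable} if it is major, and it is either terminal or has viable successors of total raw share at least $\frac12$.

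\begin{claim}\label{cl:viable}
Every root is viable.
\end{claim}
\begin{proof}
Suppose that a root $a$ is not viable, and let $Y$ be the set of nodes below it that are not major. For $b\in Y$, let $d_b$ be its depth in the forest of nodes, and let $Q_b$ be the product of the raw shares on its path. A major node that is not viable has non-viable successors of total raw share more than $\frac12$. Induction from the leaves therefore gives $\sum_{b\in Y}2^{d_b}Q_b\ge1$.

If $c$ is a successor of $b$, then $S(b)\ge6$ and $I(b,c)\le1$, so
\[
\frac{4I(b,c)}{S(b)}\le\frac23\,I(b,c)^{1/L}=\Big(\frac{\pi(c)}{\pi(b)}\Big)^{1/L}.
\]
Hence $4^{d_b}Q_b\le\pi(b)^{1/L}<1/(3n)$ for $b\in Y$. Regularity gives $y_b\ge2^{-d_b}y_a$. Summing~\eqref{f:local} over the at most $2n$ pairs, we get $\sum_{b\in Y}2^{-d_b}\le2n$. So $\sum_{b\in Y}2^{d_b}Q_b\le\frac23$, a contradiction.
\end{proof}

\paragraph{The claim forest.}
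Delete the non-viable nodes and their subtrees. Rescale the raw shares at each remaining branching node so that they sum to $1$. This multiplies them by at most $2$, so all shares are at most $\theta$.

For a node $a$, let $N(a)$ consist of $B(a)$ and the regular sinks whose parents are in $B(a)$. These sets are disjoint for distinct nodes. Each has depth at most $2L$, so $\sum_{b\in N(a)}I(a,b)\le2\cdot4^L$. Put $d_0=\lceil\eps^{-1/4}\rceil$, which is at least $d(\beta)$ for small $\eps$. A node $a$ of depth at least $d_0$ has two claims for each $b\in N(a)$: one of size $1$ on $t(b)$, and one of size $p_{t(b)}$ on the machine of $b$. Both have importance $I(a,b)/4^{L+1}$. The other nodes have no claims.

We check that this claim forest is $d_0$-sparse. Let $\xi=(1-\sqrt\eps)^{-L}$. As $\eps\to0$, we have $\xi^{2d_0+2}\to1$ and $\eta\,2^{d_0}\to\infty$. If a node $a'$ is $j$ steps below a node $a$, then every $b\in N(a')$ has $y_b\ge\xi^{-(j+2)}y_a$. By~\eqref{f:local}, the nodes within $j$ steps below $a$ claim at most $\xi^{j+2}$ on each resource. Roots have $y_a\ge\eta$. So by~\eqref{f:global} and~\eqref{lp:load}, the nodes of depth $d$ claim at most $\xi^{d+2}/\eta$ on each resource. For small $\eps$, these bounds give (S2) and (S3). We apply Theorem~\ref{thm:select}.

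\paragraph{The numbers $\alpha$.}
Fix a selected node $a$. Call a vertex of $N(a)$ \emph{refused} if it has a claim that is not granted. By (c), the refused vertices have total influence at most $4^{L+1}\beta=1/(\Gamma+32)$ on $a$. In particular, $a$ is not refused.

Consider the children of vertices of $B(a)$ that lie outside $B(a)$. Set $\alpha_c=Z$ for the selected successors, $\alpha_c=1$ for the regular sinks that are not refused, and $\alpha_c=-\kappa_c$ for all others. Then process $B(a)$ from the bottom up, computing
\[
\phi_b=\frac32\Big(\sum_{c\text{ child of }b}v_c\alpha_c-\frac18\Big).
\]
For $b\ne a$, set $\alpha_b=-\kappa_b$ if $b$ is refused, and $\alpha_b=\max\{\phi_b,-\kappa_b\}$ otherwise. The upper bound on these values at most doubles at each level, so they all lie in $[-32,\Gamma]$.

\begin{claim}\label{cl:top}
We have $\phi_a\ge0$. If $a$ is strong, then $\phi_a\ge Z$.
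\end{claim}
\begin{proof}
Compare the computation with the one in which no vertex is refused. At a refused vertex, the two values differ by at most $\Gamma+32$. At any other vertex of the block, they differ by at most the sum of $\frac32v_c$ times the differences at its children $c$. So the refusals lower $\phi_a$ by at most $1$. It suffices to prove both bounds with a surplus of $1$ when nothing is refused.

In that case $\alpha_b\ge\phi_b$ for all $b\in B(a)\setminus\{a\}$. Since $\frac32(0.99-32\sqrt\eps-\frac18)\ge\frac54$, every $b\in B(a)$ satisfies
\[
\phi_b-1\ \ge\ \frac14+\sum_c\frac32v_c(\alpha_c-1),
\]
where $c$ ranges over the children of $b$ that are regular gate vertices. Let $\partial$ be the set of regular gate vertices outside $B(a)$ whose parents are in $B(a)$. Unrolling the inequality gives
\begin{equation}\label{eq:unroll}
\phi_a-1\ \ge\ \frac14\sum_{b\in B(a)}I(a,b)+\sum_{c\in\partial}I(a,c)(\alpha_c-1).
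\end{equation}
Every $c\in\partial$ has $\alpha_c-1\ge-33$.

\Case{1} The vertex $a$ is weak. By~\eqref{eq:weak}, the right-hand side of~\eqref{eq:unroll} is at least $\frac18\sum_{l<j}I_l(a)\ge\frac18$.

\Case{2} The vertex $a$ is strong and terminal. As in Case 1, each weak vertex $c$ at distance $L$ contributes at least $I(a,c)/8$, counting its block and the vertices of $\partial$ below it. So the right-hand side is at least $\frac18(I_L(a)-S(a))-33S(a)\ge I_L(a)/16\ge Z$.

\Case{3} The vertex $a$ is branching. By (b), its selected successors have total raw share at least $\theta/2$. So the right-hand side is at least $\frac\theta2\cdot\frac{I_L(a)}{600}\cdot Z-33I_L(a)=I_L(a)\ge Z$.
\end{proof}

We can now define the plan. The roots are open and have $\alpha=0$. Going down, a gate vertex $c$ is open if its parent is open and $\alpha_c>-\kappa_c$. Every open vertex then lies in the block of a selected node, and (P1) holds.

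Property (P2) says that $\phi_b\ge\alpha_b$. It holds with equality at an open vertex that is not the top of its block. At the top of a block it follows from Claim~\ref{cl:top}, since every non-root node is strong.

Finally, call an open vertex or loaded sink in $N(a)$ shallow if the node $a$ has depth less than $d_0$, and deep otherwise. A shallow vertex $b$ has $y_b\ge\eta\,\xi^{-(d_0+2)}\ge0.9\eta$. A deep vertex is not refused, so both of its claims are granted. Thus (d) gives (P3). This proves Lemma~\ref{lem:plan}.\qed

\section{Proof of the Selection Theorem}
\label{sec:select}

Put $\gamma=1/100$ and $\rho=2^{-28}$. For nodes $b\preceq a$, let $q(a,b)$ be the product of the shares of the nodes other than $a$ on the path from $a$ to $b$. For fixed $a$ and a fixed distance, these products sum to at most $1$. We assume throughout that $d_0$ is sufficiently large in terms of $\beta$.

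\subsection{Thinning One Tree}

\begin{lemma}\label{lem:onetree}
Given a root and costs $f(b)\ge0$ on the nodes of its tree, one can find in polynomial time a subtree $\mathcal T$ that contains the root, and discard claims of total importance at most $\beta/2$ at each node of $\mathcal T$, so that:
\begin{enumerate}
\item[(i)] each node of $\mathcal T$ that is not a leaf of the claim forest has children in $\mathcal T$ of total share between $\rho/4$ and $2\rho$;
\item[(ii)] the remaining claims of $\mathcal T$ have total size at most $1+2\gamma$ on each resource;
\item[(iii)] $\sum_{b\in\mathcal T}f(b)\le\sum_b(4\rho)^{\mathrm{depth}(b)}f(b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k$ and $k'$ be claims on the same resource, made by nodes $b$ and $b'$ with lowest common ancestor $a$. Call $(k,k')$ a \emph{conflict at $a$} if $\dist(a,b')\ge\max\{\dist(a,b),d_0\}$. For a vector $\nu$ indexed by the subtree of $a$, put
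\[
\Psi_a(\nu)=\sum_{\text{conflicts }(k,k')\text{ at }a}(8/\rho)^{\dist(a,b)}\,q(a,b)\,\mu_k\,\sigma_{k'}\,\nu_b\nu_{b'} .
\]
For a set of nodes, $\Psi_a$ is evaluated at its indicator vector. Let $\iota=\beta\gamma/2$.

\emph{Construction.} We give a recursive procedure that takes a node $a$ and nonnegative costs $f$ on its subtree. It returns a subtree with top $a$ and cost at most $\sum_{b\preceq a}(4\rho)^{\dist(a,b)}f(b)$. At every node $a'$ of this subtree we will have $\Psi_{a'}\le\iota/2$. Unless $a'$ is a leaf of the claim forest, its children in the subtree will have total share in $[\rho/2,3\rho/2]$.

For a leaf $a$, return $\{a\}$. Otherwise, consider independent variables $X_c\in\{0,1\}$ of mean $\rho$, one for each child $c$ of $a$. Put $\nu_a=1$, and $\nu_b=X_c(4\rho)^{\dist(c,b)}$ for $b\preceq c$. Let $C=\sum_{b\preceq a,\,b\ne a}(4\rho)^{\dist(a,b)}f(b)$, and define
\[
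F=\frac1C\sum_{b\ne a}f(b)\nu_b+\frac2\iota\,\Psi_a(\nu)+\frac4{\rho^2}\Big(\sum_cq_cX_c-\rho\Big)^2,
\]
omitting the first term if $C=0$. The first term has expectation $\frac14$, and the third has expectation at most $4\theta/\rho=\frac1{32}$. In a conflict at $a$, either $b=a$, or $b$ and $b'$ lie below different children. So $\nu_b$ and $\nu_{b'}$ are independent, and (S2) gives
\[
\mathbb E\,\Psi_a(\nu)\le\sum_{j'\ge d_0}\ \sum_{j\le j'}32^{j}(16\rho)^{j'}\le2^{-d_0}\le\iota/8 .
\]
Thus $\mathbb EF<1$. Since $F$ is a quadratic polynomial in the $X_c$, the method of conditional expectations finds values with $F<1$.

Now take the children $c$ with $X_c=1$ one at a time. With all other coordinates fixed, $F$ is an affine function of $(\nu_b)_{b\preceq c}$ with nonnegative coefficients. Call the procedure on $c$ with these coefficients as costs, and replace these coordinates by the indicator vector of the result. This does not increase $F$. At the end, each of the three terms of $F$ is at most $1$, which gives the three required properties. The procedure is called at most once for each node. We run it at the root and call the result $\mathcal T_0$.

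\emph{Pruning.} From here on, all nodes and conflicts are those of $\mathcal T_0$. Rescale the shares so that they sum to $1$ below each non-leaf node, and call them $\tilde q$. Then $\tilde q_c\le2q_c/\rho$. Let $h_a(b)$ be the sum of $\mu_k\sigma_{k'}$ over the conflicts $(k,k')$ at $a$ in which $k$ belongs to $b$. Define
\[
G(c)=\sum_{b\preceq c}4^{\dist(c,b)}\tilde q(c,b)\,h_c(b),\qquad
H(c)=\sum_{b\preceq c}4^{\dist(c,b)}\tilde q(c,b)\sum_{a:\,c\preceq a}h_a(b).
\]
We have $G(c)\le\Psi_c\le\iota/2$ for every $c$, and $H=G$ at the root. For every node $c$,
\[
\sum_{c'\text{ child of }c}\tilde q_{c'}\big(H(c')-G(c')\big)\le H(c)/4 .
\]
Suppose that $H(c)\le\iota$ and $c$ is not a leaf. By Markov's inequality, children of total rescaled share at least $\frac12$ have $H(c')-G(c')\le\iota/2$, and hence $H(c')\le\iota$. Obtain $\mathcal T$ by deleting every node with $H>\iota$, together with its subtree. Then (i) and (iii) hold.

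Discard a claim $k$ if the claims $k'$ for which $(k,k')$ is a conflict have total size more than $\gamma$. At a node $b\in\mathcal T$ we have $\sum_ah_a(b)\le H(b)\le\iota$. So the discarded importance at $b$ is at most $\iota/\gamma=\beta/2$.

To prove (ii), fix a resource. Take a remaining claim $k$ on it whose node $b$ has the least depth. The claims $k'$ for which $(k,k')$ is a conflict have total size at most $\gamma$. Every other remaining claim on this resource, including $k$, belongs to a node $b'$ with $\dist(a,b)\le\dist(a,b')<d_0$, where $a$ is the lowest common ancestor of $b$ and $b'$. By (S1), $b$ has an ancestor at distance $d_0$, and all these nodes $b'$ lie within distance $2d_0$ below it. By (S3), their claims have total size at most $1+\gamma$.
\end{proof}

\subsection{Combining the Trees}

Put $\lambda=32/\rho=1/(4\theta)$ and $K=1000/(\beta\gamma^2)$. Each root makes \emph{attempts} with weights $W=1,2,4,\dots$ in turn. An attempt is either rejected, or it \emph{plants} a fresh copy of a tree given by Lemma~\ref{lem:onetree}, without the discarded claims. Some nodes of planted trees are \emph{active}. The nodes that are active at the end will be the selected ones.

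\paragraph{Weights and damage.}
In an attempt of a root $a$ with weight $W$, a node $b$ of depth $d$ has \emph{weight} $w(b)=W\lambda^dq(a,b)$. In a planted tree, the children of a non-leaf node $b$ have total weight between $8w(b)$ and $64w(b)$. Each of them has weight at most $w(b)/4$.

A claim $k$ of $b$ has weight $w(b)\mu_k$ and \emph{density} $w(b)\mu_k/\sigma_k$. Its \emph{class} is the integer $\ell$ for which the density lies in $[K^\ell,K^{\ell+1})$. A \emph{cell} is a resource together with a class. A \emph{window} is a resource together with two consecutive classes. Each claim lies in one cell and in two windows.

The algorithm may permanently \emph{deny} a portion of a claim. A portion has the same density as the claim. The \emph{damage} $\Phi(b)$ of a planted node is defined by
\[
w(b)\,\Phi(b)=\frac{2}{\beta\gamma}\sum_{c\preceq b}4^{-\dist(b,c)}\cdot(\text{weight denied at }c).
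\]
Damage never decreases, and $\sum_{c\text{ child of }b}w(c)\Phi(c)\le4w(b)\Phi(b)$.

The following terms refer to the whole history of the algorithm, including trees that have been removed. Once one of them applies, it applies forever.
\begin{itemize}
\item A cell $(r,\ell)$ is \emph{closed} if the claims on $r$ of classes at least $\ell+2$, made by nodes that have ever been active, have total size at least $\gamma$.
\item A claim of a planted node is \emph{$d$-near} if its node lies at distance at most $4d$ below a node that has ever been active.
\item A window is \emph{$d$-crowded} if its $d$-near claims have total size at least $\gamma$.
\end{itemize}
In a new attempt, a claim at depth $d$ is \emph{blocked} if its cell is closed or one of its windows is $d$-crowded.

\paragraph{The algorithm.}
Repeatedly apply the first of the following rules that is applicable.
\begin{enumerate}
\item If a closed cell contains portions that are not yet denied, deny them.
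\item If an active node has $\Phi>1$, \emph{retire} it: make it and all its descendants inactive. If it is a root, remove its tree.
\item If an active non-leaf node $b$ has active children of total weight less than $w(b)/4$, activate another child with $\Phi\le\frac34$.
\item If a root has no tree, make its next attempt, with weight $W$. For a node $b$ of depth $d$, let $f(b)$ be $\frac2{\beta\gamma}4^{-d}$ times the weight of its blocked claims. If $\sum_b(4\rho)^{\mathrm{depth}(b)}f(b)>W/2$, reject the attempt. Otherwise, do the following.
\begin{enumerate}
\item Plant the tree given by Lemma~\ref{lem:onetree} for the costs $f$, and deny its blocked claims.
\item For each unblocked claim $k$ of the new tree, at depth $d$ say, and for each of its two windows, \emph{evict} size $\sigma_k$ from that window. This means denying that much of the undenied portions of older trees that are not $d$-near, or all of them if there is less.
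\item Activate the root. By Lemma~\ref{lem:onetree}(iii), it has $\Phi\le\frac12$.
\end{enumerate}
\end{enumerate}

Rule 3 can always be carried out. Since $\Phi(b)\le1$, the children with $\Phi\le\frac34$ have total weight at least $(8-\frac{16}3)w(b)>w(b)/4$. No node is activated twice, because a node that has become inactive either has $\Phi>1$ or has a parent that has become inactive.

\begin{claim}\label{cl:window}
After each application of a rule, the undenied portions of the current trees have total size at most $1+3\gamma$ in each window.
\end{claim}
\begin{proof}
Only Rule 4 adds portions. If every eviction in a window finds enough to deny, the total in that window does not grow. Otherwise, for some $d$, all older undenied portions left in the window are $d$-near, while the window is not $d$-crowded. Their size is then less than $\gamma$. The new tree adds at most $1+2\gamma$ by Lemma~\ref{lem:onetree}(ii).
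\end{proof}

\begin{claim}\label{cl:attempts}
If the forest has $N$ roots, the algorithm makes at most $3N$ attempts.
\end{claim}
\begin{proof}
Stop the algorithm at any moment. Let $\Omega$ be the total weight of all attempts, and let $V$ be that of the rejected attempts. Let $A$ be the total weight of the nodes that have ever been active. Let $U$ be the total weight of the retired nodes, not counting descendants that became inactive with them.

Consider a node $b$ just after the last activation of one of its children. Its active children have weight at most $w(b)/2$, and all its other previously active children have been retired. Summing over $b$ and adding the roots gives $A\le\Omega+A/2+U$, that is,
\begin{equation}\label{eq:A}
A\le2\Omega+2U .
\end{equation}

Next we bound the closed cells. If $\ell$ is the highest closed class of a resource, then the nodes that have ever been active claim weight at least $\gamma K^{\ell+2}$ on it. These claims have total weight at most $A$ over all resources. Therefore
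\begin{equation}\label{eq:closed}
\sum_{\text{closed cells }(r,\ell)}K^{\ell+1}\le\frac{2A}{\gamma K}.
\end{equation}

\emph{Retirements.} Rule 1 applies at most once to each cell, since later claims in a closed cell are blocked. By Claim~\ref{cl:window} and~\eqref{eq:closed}, it denies total weight at most $4A/(\gamma K)$. A new claim at depth $d$ evicts at most $2K^2$ times its own weight. The evicted portions lie at distance more than $4d$ below every active ancestor. The claims at depth $d$ of a planted tree have total weight at most $64^dW$.

Suppose that weight $\omega$ is denied at a node whose active ancestors are all at distance at least $j$. This raises the sum of $w(b)\Phi(b)$ over the active nodes by at most $\frac2{\beta\gamma}\cdot\frac43\cdot4^{-j}\omega$. Denials in Rule 4(a) affect no active node. The damage of a retired node rose by more than $\frac14$ while it was active. Hence
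\begin{equation}\label{eq:U}
U\le\frac{11}{\beta\gamma}\Big(\frac{4A}{\gamma K}+2K^2\,\Omega\sum_{d\ge d_0}64^d\,4^{-4d}\Big)\le\frac{A+\Omega}{20}.
\end{equation}

\emph{Rejections.} The $d$-near claims have total weight at most $\sum_{j\le4d}64^jA\le2\cdot2^{24d}A$. A $d$-crowded window with classes $\ell$ and $\ell+1$ contains at least $\gamma K^\ell$ of this weight, and each claim lies in two windows. Together with~\eqref{eq:closed}, this shows that the cells $(r,\ell)$ that block claims at depth $d$ satisfy
\[
\sum K^{\ell+1}\le\frac{10K^2}{\gamma}\,2^{24d}A .
\]
The attempts of one root have distinct powers of two as their weights. Fix a claim $k$ of the claim forest. Its weights in the attempts that put it in class $\ell$ therefore sum to at most $2K^{\ell+1}\sigma_k$. By (S2), the claims at depth $d$ that fall in the cell $(r,\ell)$ have total weight at most $2K^{\ell+1}4^d$ over all attempts of all roots. Adding up the rejection conditions gives
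\begin{equation}\label{eq:V}
V\le\frac{4}{\beta\gamma}\sum_{d\ge d_0}\rho^d\cdot2\cdot4^d\cdot\frac{10K^2}{\gamma}\,2^{24d}A
=\frac{80K^2A}{\beta\gamma^2}\sum_{d\ge d_0}4^{-d}\le\frac A{20}.
\end{equation}

Inequalities~\eqref{eq:A} and~\eqref{eq:U} give $A\le\frac73\Omega$. Then~\eqref{eq:U} and~\eqref{eq:V} give $U+V\le\Omega/3$. Every attempt of a root other than its first follows an attempt of half the weight that was rejected or whose root was retired. So $\Omega\le N+2(U+V)\le N+\frac23\Omega$, and $\Omega\le3N$. Each attempt has weight at least $1$, which proves the claim.
\end{proof}

Each planted node is activated at most once, so Claim~\ref{cl:attempts} shows that the algorithm stops in polynomial time. Select the nodes that are active at the end. Grant each of their undiscarded claims of which at most a $\gamma$ fraction has been denied.

Rule 4 does not apply, so (a) holds. Rule 3 does not apply, so the selected children of a selected non-leaf node have total share at least $1/(4\lambda)=\theta$. This is (b). A selected node $b$ has $\Phi(b)\le1$, so the weight denied at $b$ is at most $\beta\gamma\,w(b)/2$. Its claims that lost more than a $\gamma$ fraction thus have total importance at most $\beta/2$. Adding the discarded claims gives (c).

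For (d), fix a resource $r$, and let $\ell$ be the lowest class of a granted claim on $r$. Rule 1 does not apply, so the cell $(r,\ell)$ is not closed. The granted claims of classes at least $\ell+2$ therefore have total size less than $\gamma$. By Claim~\ref{cl:window}, those of classes $\ell$ and $\ell+1$ have total size at most $(1+3\gamma)/(1-\gamma)$. The sum is less than $1.06$. This proves Theorem~\ref{thm:select}.\qed

\section{Discussion}
\label{sec:discussion}

With two machines per job, a set of machines that serves the purpose of the advice can be computed in polynomial time. This puts the approximability of \UGB{} strictly below the integrality gap of its configuration LP. The right constant remains unknown. Our analysis is wasteful in many places, but a ratio close to the lower bound of $3/2$ would presumably need other methods.

The result does not settle $R||C_{\max}$ in general. We used that a displaced job has a single destination. This keeps the forest of consequences polynomial in size, and it makes the LP values decay slowly along regular paths. Both properties can fail when a job has three machines. Theorem~\ref{thm:select} does not depend on the scheduling model, and it may be useful in other problems that ask for many compatible trees.

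\end{document}
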